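\documentclass[a4paper]{article}
\usepackage{a4}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\ep}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\1}{\mathbf 1}

\theoremstyle{plain}
 \newtheorem{thm}{Theorem}
 \newtheorem{lem}[thm]{Lemma}
 \newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
 \newtheorem*{cond}{Conditions}

\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Singularity of Full Scaling Limits of Strongly Correlated Gaussian Percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

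\begin{document}

\maketitle

\begin{abstract}
 We consider percolation of the positive set of a planar Gaussian field whose covariance decays like $|x|^{-a}$. Weinrib predicted in 1984 that such correlations change the universality class if $a<3/2$. We prove this for full scaling limits, in the whole range $0<a<3/2$. In the Quad-Crossing-Topology, the model does not converge to the scaling limit of critical Bernoulli percolation. It stays away from that limit on a positive proportion of scales, and it has a sub-sequential limit which is singular with respect to it in every open set. The results hold for a general class of positively correlated fields, including the Cauchy fields and arbitrarily weak long-range perturbations of the Bargmann--Fock field.
\end{abstract}

\begin{small}
\noindent
\textit{AMS Mathematics Subject Classification 2020:} 60K35, 60G60, 60G30, 82B43, 82B27\\
\textit{Keywords:} Gaussian field, percolation, extended Harris criterion, full scaling limit, singular
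\end{small}

\section{Introduction}

Critical site percolation on the triangular lattice has a conformally invariant full scaling limit, by the work of Smirnov \cite{s01} and of Camia and Newman \cite{cn06}. It can be described by its loops, which form a ${\rm CLE}_6$, or by the set of crossed quads, as proposed by Schramm and Smirnov \cite{ss11}. The same limit is expected for a large class of dependent models, and it is a basic question where this class ends.

Gaussian fields are the standard setting for this question. Let $f$ be a centred, stationary, continuous Gaussian field on the plane. We colour $\{f\ge0\}$ blue and $\{f<0\}$ yellow. The model is self-dual and its interfaces are the nodal lines of $f$. Suppose that the covariance is positive and decays like $|x|^{-a}$. Extending the criterion of Harris \cite{h74}, Weinrib and Halperin \cite{wh83} and Weinrib \cite{w84} predicted that the model behaves like Bernoulli percolation if $a>3/2$, and that it belongs to another universality class if $a<3/2$. See \cite{bs07} for the application of this criterion to nodal lines. The heuristic reason is that the average of $f$ over a box of size $R$ is of order $R^{-a/2}$, while the critical window of Bernoulli percolation has width $R^{-3/4}$.

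Much of the rigorous work concerns properties which these models share with Bernoulli percolation. Russo--Seymour--Welsh estimates (RSW) were obtained by Beffara and Gayet \cite{bg17} for rapidly decaying covariances, and by Muirhead and Vanneuville \cite{mv20} for $a>2$. By the theorem of K\"ohler-Schindler and Tassion \cite{kst23}, they do not require any decay. The critical level is zero in great generality \cite{mrv23}. Effects of strong correlations are known away from the critical level: Muirhead and Severo \cite{ms24} showed that subcritical connection probabilities decay sub-exponentially if $a\le1$. There are also inequalities for critical exponents in the spirit of Chayes, Chayes, Fisher and Spencer \cite{ccfs86}, see for instance \cite{dm23}. But such results do not decide whether the critical scaling limit is the Bernoulli one. A scaling limit only sees bounded ratios of scales. The usual passage from there to exponents, as in \cite{sw01}, rests on the independence of disjoint annuli, and here the correlations between annuli do not vanish in the limit. To our knowledge, convergence to the Bernoulli limit has not been excluded for these fields, for any value of $a>0$.

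The main result of the present note excludes it for all $a\in(0,3/2)$, which is the full predicted range. We also show that some sub-sequential scaling limit is singular with respect to the Bernoulli limit. We do not prove that the scaling limit is unique, and we do not address the other half of the prediction, i.e.\ convergence for $a>3/2$.

The proofs build on an idea of Aumann \cite{a14}, who, following Nolin and Werner \cite{nw09}, showed that different nearcritical full scaling limits are singular. The idea is to count the crossed boxes among $N^2$ disjoint ones. This count has fluctuations of order $N$, so it detects any perturbation whose effect on one box is much larger than $1/N$. In \cite{a14}, the effect on one box is bounded from below by a sum of four-arm probabilities.

We first use this idea backwards. Raising $f$ by $(Nr)^{-a/2}$ on $N^2$ boxes of size $r$ \emph{cannot} be detected, since it is achieved by a Cameron--Martin shift of bounded norm. If the boxes are almost independent, the effect on one box is therefore at most of order $1/N$. As $a<2$, it follows that crossings at scale $r$ do not feel shifts of size $r^{-a/2}$, which is just the size of the influence of the other scales. This robustness replaces independence. It allows us to glue four-arm events over all scales and to recover the Bernoulli exponent $5/4$. The resulting sum of four-arm probabilities is too large if $a<3/2$. Finally, we use the count of boxes in its original direction to obtain the singularity.

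The truncation of the white noise and the use of Cameron--Martin shifts are common tools in this area, see \cite{mv20,dm23}. The gluing of arms by positive association goes back to Kesten \cite{k87}. In section~\ref{sec:results}, we introduce the model and state all theorems and lemmas. They are proved in section~\ref{sec:proofs}.

\section{Results}\label{sec:results}

We identify $\R^2$ with $\C$, write $B(z,r)$ for closed discs and set $\jp{x}:=(1+|x|^2)^{1/2}$. Let $(S,\nu)$ be a $\sigma$-finite measure space, which may be a single point, and let $W$ be a white noise on $\C\times S$. We consider the field
$$ f(x):=\int_{\C\times S} q(x-y,\la)\,W(dy,d\la)\,. $$

\begin{cond}
 Throughout, we assume that the following holds for some $a\in(0,2)$ and $c_0,C_0>0$.
 \begin{enumerate}
  \item \label{en:pos}\emph{The kernel is positive and symmetric:}

  We have $q\ge0$, and each $q(\cdot,\la)$ is invariant under the symmetries of the square $[-1,1]^2$.
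  \item \label{en:dec}\emph{The correlations decay at least like $|x|^{-a}$:}

  The map $x\mapsto q(x,\cdot)\in L^2(\nu)$ is continuously differentiable, and
  $$ \|q(x,\cdot)\|_{L^2(\nu)}+\jp{x}\,\|\nabla q(x,\cdot)\|_{L^2(\nu)}\le C_0\jp{x}^{-1-a/2}\,. $$
  \item \label{en:spec}\emph{They do not decay faster:}

  The spectral density $\varrho$ of $f$ satisfies $\varrho(\xi)\ge c_0|\xi|^{a-2}$ for $0<|\xi|\le c_0$.
 \end{enumerate}
\end{cond}

By condition \ref{en:dec}, we may assume that $f$ is continuous.

We use the set-up of \cite[Section 1.3]{ss11}. A quad is a homeomorphism from $[0,1]^2$ onto a subset of $\C$. A crossing is a compact connected subset of its image which meets the left and the right side. For a continuous function $g$, let $T_g(Q)$ be the maximum of $\min_K g$ over all crossings $K$ of $Q$. Then $T_g(Q)>\ell$ if and only if $g>\ell$ on some path in $Q$ from left to right. By planar duality, $T_g(Q)<\ell$ if and only if $g<\ell$ on some path in $Q$ from bottom to top.

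The set $\{Q:T_f(RQ)\ge0\}$ of quads which are crossed at scale $R$ is an element of the space $\HH$ of closed lower sets of quads. We denote its law by $P_R$. With the Quad-Crossing-Topology, $\HH$ is compact and metrizable, so $P_R$ has limit points as $R\to\infty$. For open $D\subset\C$, let $\HH_D$ be the corresponding space for quads in $D$. The restriction $\HH\to\HH_D$ is continuous.

Let $P^0$ be the scaling limit on $\HH$ of critical site percolation on the triangular lattice, see \cite{cn06} and \cite[Section 2.3]{gps13}. It is invariant under translations and scalings. For each quad, the event that it is crossed has a boundary of $P^0$-probability zero \cite[Lemma~5.1]{ss11}. In particular, crossing events in disjoint discs are independent under $P^0$.

For a finite set $\QQ$ of quads, we call the subset of its crossed members the \emph{pattern} of $\QQ$. Let $d_\QQ(R)$ be the total variation distance between the laws of this pattern under $P_R$ and under $P^0$. If $P_R$ converged to $P^0$, then $d_\QQ(R)$ would tend to zero for every $\QQ$. We can now state the main theorem.

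\begin{thm}\label{thm:main}
 Let conditions \ref{en:pos}--\ref{en:spec} hold with $0<a<3/2$. Then there are a finite set $\QQ$ of quads and $\de>0$ such that
 $$ \liminf_{n\to\infty}\ \frac1n\,\#\big\{m\in\{1,\ldots,n\}: d_\QQ(e^m)>\de\big\}\,>\,0\,. $$
 In particular, $P_R$ does not converge to $P^0$ as $R\to\infty$.
\end{thm}

The difference can even be seen in a single sample, inside an arbitrarily small window.

\begin{thm}\label{thm:sing}
 Under the same assumptions, $P_R$ has a limit point $P$, as $R\to\infty$, such that for every non-empty open set $D$, the restrictions of $P$ and $P^0$ to $\HH_D$ are singular with respect to each other. In particular, if the scaling limit exists, it is singular with respect to $P^0$.
\end{thm}

The strength of the long-range part of the field plays no role. In the following corollary, $\alpha=0$ gives the Cauchy fields, while $\alpha=1$ and a small $\beta$ give a weak perturbation of the Bargmann--Fock field.

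\begin{corol}\label{cor:ex}
 Let $0<a<3/2$, $\alpha\ge0$ and $\beta>0$. The conclusions of both theorems hold for the centred Gaussian field with covariance
 $$ \E[f(0)f(x)]=\alpha\, e^{-|x|^2/2}+\beta\,(1+|x|^2)^{-a/2}\,. $$
\end{corol}

Theorem~\ref{thm:main} rests on three lemmas. Like all lemmas below, they hold for every $a\in(0,2)$. The first one says that crossings are robust at scales where the model resembles Bernoulli percolation.

\begin{lem}\label{lem:robust}
 For every quad $Q$ and all $M,\ep>0$, there are a finite set $\QQ$ of quads and $\de>0$ such that for all $r\ge1$:
 $$ d_\QQ(r)\le\de\quad\Longrightarrow\quad \PP\big[|T_f(rQ)|\le Mr^{-a/2}\big]\le\ep\,. $$
\end{lem}

The other two concern a four-arm event. We use the coordinates $x=e^{s+i\theta}$ and define the cones
$$ K_j:=\{|\theta-j\pi/2|\le\pi/8\}\,,\qquad j\in\{0,1,2,3\}\,. $$
For $\rho,A\ge1$ and $R\ge e^2\rho$, let $\A_4(\rho,A,R)$ be the event that $|f|\le A$ on $B(0,\rho)$ and that, for each $j$, there is a path from $B(0,\rho)$ to $\partial B(0,eR)$ which is contained in $B(0,R/e^2)\cup K_j$ and on which $(-1)^jf>0$. The upper bound is a variant of the inequality of \cite{ccfs86}.

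\begin{lem}\label{lem:upper}
 For fixed $\rho$ and $A$, we have $\PP[\A_4(\rho,A,R)]\le R^{-(2-a/2)+o(1)}$ as $R\to\infty$.
\end{lem}

\begin{lem}\label{lem:lower}
 For every $\ep>0$, there are $\La\in\N$, a finite set $\QQ$ of quads and constants $\de,A,C>0$ such that for all $n\ge3$
 $$ \PP\big[\A_4(e^\La,A,e^{n\La})\big]\ \ge\ \exp\big(-(\tfrac54+\ep)n\La-C(b_n+1)\big)\,, $$
 where $b_n:=\#\{k\in\{1,\ldots,n-1\}: d_\QQ(e^{k\La})>\de\}$.
\end{lem}

To prove them, we need some shifts of small norm. Let $\|u\|$ denote the Cameron--Martin norm associated with $f$. Up to a constant factor, $\|u\|^2$ equals $\int|\hat u|^2/\varrho$. Fix a smooth $\vartheta\ge0$ with support in $(-1,1)$ and $\sum_{m\in\Z}\vartheta(\cdot-m)=1$. For finite $I\subset\N$, we set
$$ \psi_I(x):=\sqrt2\,\cos(2\theta)\,|x|^{-a/2}\sum_{m\in I}\vartheta(s-m)\,. $$

\begin{lem}\label{lem:shift}
 There are constants $C,m_0$ such that the following holds.
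 \begin{enumerate}
  \item[(a)] There is a Schwartz function $\varphi\ge0$ with $\varphi\ge1$ on $B(0,1)$ such that the functions $u_r:=r^{-a/2}\varphi(\cdot/r)$ satisfy $\|u_r\|\le C$ for all $r\ge1$.
  \item[(b)] For every finite $I\subset\N\cap[m_0,\infty)$, there is a function $v_I$ with $\|v_I\|^2\le C\,\#I$ and $|v_I(x)-\psi_I(x)|\le\frac14\jp{x}^{-a/2}$ for all $x$.
 \end{enumerate}
\end{lem}

We also need the following estimates. They are essentially known, and we include proofs in order to cover our conditions.

\begin{lem}\label{lem:basic}
 Let $Q$ be a quad, $\QQ$ a finite set of quads and $Q'$ an axis-parallel rectangle. There are $c,C>0$ such that for all $r\ge1$:
 \begin{enumerate}
  \item[(a)] $\PP[|T_f(rQ)|\le tr^{-a/2}]\le Ct$ for all $t\ge0$.
  \item[(b)] If $z\ne0$ and the events $F,F'$ are determined by the patterns of $\QQ$ and $\QQ+z$, respectively, then $|P_r[F\cap F']-P_r[F]P_r[F']|\le C|z|^{-a/4}$.
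  \item[(c)] $\PP[T_f(rQ')>0]\ge c$.
 \end{enumerate}
\end{lem}

Finally, we have to express the four-arm exponent of $P^0$ by finitely many quads, in a form which can be glued. For an integer $\La\ge10$, let $r_k:=e^{k\La}$ and
$$ U_j:=\{-1\le s\le\La+1\}\cap\big(K_j\cup\{2\le s\le\La-2\}\big)\,,\qquad V_j:=\{|s|\le1\}\cap K_j\,. $$
A \emph{$j$-link of level $k$} consists of two paths. Its \emph{arm} lies in $r_kU_j$ and joins the circles $s=k\La-1$ and $s=(k+1)\La+1$. Its \emph{bar} lies in $r_kV_j$ and joins the two sides of the cone $K_j$. The link is \emph{straight} if it is contained in $K_j$. Note that the bar of a $j$-link of level $k$ meets its own arm and the arm of every $j$-link of level $k-1$, since both arms cross $r_kV_j$ radially.

\begin{lem}\label{lem:perc}
 Let $\ep>0$. For all large enough $\La\in\N$, there are a finite set $\QQ_0$ of quads and an event $\G$, determined by the pattern of $\QQ_0$, with $P^0[\G]\ge e^{-(5/4+\ep)\La}$ and the following property. Let $g$ be continuous and $\ell\ge0$. If $\{Q:T_g(Q)\ge0\}\in\G$ and $|T_g(Q)|>\ell$ for all $Q\in\QQ_0$, then for each $j$ there is a $j$-link of level $0$ on which $(-1)^jg>\ell$.
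\end{lem}

\section{Proofs}\label{sec:proofs}

We first prove Lemmas \ref{lem:robust}--\ref{lem:lower}, then the theorems and the corollary, and finally Lemmas \ref{lem:shift}--\ref{lem:perc}, whose proofs do not use the preceding ones. The constants $c,C>0$ may change from line to line. We use four standard facts on Gaussian fields.
\begin{itemize}
 \item[(G1)] If $\|u\|<\infty$, the law of $f+u$ has the density $\exp(I(u)-\|u\|^2/2)$ with respect to the law of $f$. Here $I(u)$ is linear in $u$ and centred Gaussian with variance $\|u\|^2$.
 \item[(G2)] If $0<\|u\|<\infty$, then $f=\tilde f+\zeta u$, where $\zeta:=I(u)/\|u\|^2$ is independent of $\tilde f$ and has standard deviation $1/\|u\|$.
 \item[(G3)] Increasing events of a Gaussian process with non-negative covariances are positively correlated \cite{p82}.
 \item[(G4)] If $g$ is centred Gaussian on a disc of radius $\rho$, with $\E[g(x)^2]\le\sigma^2$ and $\E[(g(x)-g(y))^2]\le\sigma^2|x-y|^2/\rho^2$, then $\E[\sup|g|]\le C\sigma$. This follows from Dudley's bound.
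\end{itemize}
Let $Q$ be a quad inside $B(0,d)$, where $d\ge1$, and let $r\ge1$. We apply (G2) to $u=u_{dr}$. By Lemma~\ref{lem:shift}, the standard deviation $\sigma$ of $\zeta$ is at least $c$, and $u$ is comparable to $r^{-a/2}$ on $rQ$. Hence $t\mapsto T_{\tilde f+tu}(rQ)$ is increasing, with difference quotients comparable to $r^{-a/2}$. Its unique zero $\tau$ is independent of $\zeta$. The variables $T_f(rQ)$ and $\zeta-\tau$ have the same sign, and
\begin{equation}\label{eq:tau}
 c\,|\zeta-\tau|\ \le\ r^{a/2}\,|T_f(rQ)|\ \le\ C\,|\zeta-\tau|\,,
\end{equation}
with constants which depend on $d$, but not on $r$.

\begin{proof}[Proof of Lemma \ref{lem:robust}]
 Let $Q$ lie in $B(0,d)$ with $d\ge1$. For $N\in\N$, let $\QQ$ consist of the $N^2$ quads $Q+3dz$, $z\in\{1,\ldots,N\}^2$. They lie in disjoint discs inside $B(0,6dN)$. Let $X(f)$ be the number of $Q'\in\QQ$ with $T_f(rQ')\ge0$. Under $P^0$, the number of crossed members of $\QQ$ has variance at most $N^2/4$. So there is $\de=\de(N)>0$ such that $d_\QQ(r)\le\de$ implies $\Var[X(f)]\le N^2$. We consider such an $r$.

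 The shift $v:=u_{6dNr}$ is at least $h:=(6dNr)^{-a/2}$ on all quads $rQ'$, $Q'\in\QQ$. Using stationarity, (G1) and the Cauchy--Schwarz Inequality, we get
 \begin{eqnarray*}
  N^2\,\PP[-h\le T_f(rQ)<0] &\le& \E[X(f+v)]-\E[X(f)]\\
  &=& \Cov\big[X(f),e^{I(v)-\|v\|^2/2}\big]\\
  &\le& N\big(e^{\|v\|^2}-1\big)^{1/2}\ \le\ CN\,.
 \end{eqnarray*}
 By \eqref{eq:tau}, it follows that
 $$ \PP[\tau-h'\le\zeta<\tau]\le C/N\qquad\text{with}\quad h':=cN^{-a/2}\le1\,. $$

 Again by \eqref{eq:tau}, the event $|T_f(rQ)|\le Mr^{-a/2}$ implies $|\zeta-\tau|\le M'$ for some $M'=M'(M,d)\ge1$. Let $B\ge1$. If $|\tau|\le B\sigma+M'$, the logarithmic derivative of the density of $\zeta$ on $[\tau-M',\tau+M']$ is bounded by $(B\sigma+2M')/\sigma^2$. As $\sigma\ge c$, the density varies on that interval by at most a factor which depends only on $B$ and $M'$. Conditioning on $\tau$, we conclude
 \begin{eqnarray*}
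  \PP\big[|T_f(rQ)|\le Mr^{-a/2}\big] &\le& \PP[|\zeta|>B\sigma]+\frac{C(B,M')}{h'}\,\PP[\tau-h'\le\zeta<\tau]\\
  &\le& 2e^{-B^2/2}+C(B,M',d)\,N^{a/2-1}\,.
 \end{eqnarray*}
 Since $a<2$, this is at most $\ep$ if we choose first $B$ and then $N$ large enough.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:upper}]
 Constants may depend on $\rho$ and $A$. Let $Q$ be the square $[-R,R]^2$. For $\|u\|<\infty$, we set
 $$ L(u):=\frac{d}{dt}\Big|_{t=0}\PP[T_{f+tu}(Q)\ge0]=\E\big[\1_{\{T_f(Q)\ge0\}}I(u)\big]\,. $$
 The functional $L$ is linear, $|L(u)|\le\|u\|$, and $L(u)\ge0$ if $u\ge0$ on $Q$. For $z\in\Z^2$ with $|z|\le R/10$, let $\varphi_z:=\varphi((\cdot-z)/\rho)$. The sum of these functions is bounded by a constant, hence by $CR^{a/2}u_{2R}$ on $Q$. Therefore
 \begin{equation}\label{eq:sum}
  \sum_z L(\varphi_z)\ \le\ CR^{a/2}L(u_{2R})\ \le\ CR^{a/2}\,.
 \end{equation}

 Now we fix $z$ and write $f=\tilde f+\zeta\varphi_z$ according to (G2). The density $\gamma$ of $\zeta$ depends neither on $z$ nor on $R$. As $\varphi_z\ge0$, there is $\tau_z\in[-\infty,\infty]$, depending only on $\tilde f$, such that $T_{\tilde f+t\varphi_z}(Q)\ge0$ if and only if $t\ge\tau_z$. Thus $L(\varphi_z)=\E[\gamma(\tau_z)]$.

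 Suppose that the translate of $\A_4(\rho,A,R)$ by $z$ occurs. The disc $B(z,R/e^2)$ lies in the interior of $Q$, the circle $\partial B(z,eR)$ lies outside $Q$, and each cone $z+K_j$ meets only one side of $Q$. So the two positive arms join $B(z,\rho)$ to the right and left side of $Q$, and the two negative arms join it to the top and bottom. Adding $(A+1)\varphi_z$ makes $f$ positive on $B(z,\rho)$ and preserves the positive arms, so it creates a crossing. Likewise, subtracting $(A+1)\varphi_z$ blocks all crossings. Hence $|\zeta-\tau_z|\le A+1$.

 If $B\ge1$, $|t|\le B$ and $|t-\tau_z|\le A+1$, then $\gamma(t)\le e^{CB}\gamma(\tau_z)$. It follows that
 $$ \PP[\A_4(\rho,A,R)]\ \le\ \PP[|\zeta|>B]+2(A+1)e^{CB}L(\varphi_z)\,. $$
 We choose $B$ to be a multiple of $\sqrt{\log R}$ such that the first term is at most $R^{-2}$. Then $e^{CB}=R^{o(1)}$. Averaging over the at least $cR^2$ points $z$ and using \eqref{eq:sum} completes the proof.
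\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:lower}]
 Choose $\ep'>0$ with $(1+\ep')(\frac54+2\ep')\le\frac54+\ep$. Fix $\La>m_0$ so large that $e^{\ep'\La}\ge4$ and that Lemma~\ref{lem:perc} applies with $\ep'$. Let $\QQ_0$ and $\G$ be given by that lemma, and set $p:=e^{-(5/4+\ep')\La}$. From now on, constants may depend on $\La$ and $\ep'$, but not on $n$.

 \emph{Step 1: Splitting the field.}
 Let $\chi:\C\to[0,1]$ be smooth, equal to $1$ on $B(0,\frac12)$ and supported in $B(0,1)$. We set $\chi_x(y):=\chi(100(x-y)/\jp{x})$ and
 $$ f^\flat(x):=\int\chi_x(y)\,q(x-y,\la)\,W(dy,d\la)\,,\qquad g:=f-f^\flat\,. $$
 If $|x|\ge r_1/e^2$, then $f^\flat(x)$ depends only on the noise in $B(x,|x|/99)$. The circles $s=k\La-\frac32$, $1\le k\le n$, cut the plane into zones $Z_0,\ldots,Z_n$, numbered from the inside. Let $g_m$ be the contribution of the noise in $Z_m$ to $g$.

 The kernel $\kappa(x,y):=(1-\chi_x(y))\,q(x-y,\cdot)$ of $g$ vanishes unless $|x-y|\ge\jp{x}/200$. So condition \ref{en:dec} yields
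 $$ \|\kappa(x,y)\|_{L^2(\nu)}+\jp{x}\,\|\nabla_x\kappa(x,y)\|_{L^2(\nu)}\le C(\jp{x}+|y|)^{-1-a/2}\,. $$
 Let $w_m(x):=\min\{\jp{x}/r_m,\,r_m/\jp{x}\}^{a/4}$. For $|x|\le e^2r_n$ and $0\le m\le n$,
 $$ \int_{Z_m}(\jp{x}+|y|)^{-2-a}\,dy\ \le\ C\min\big\{r_m^{-a},\,r_m^2\jp{x}^{-2-a}\big\}\ \le\ C\jp{x}^{-a}w_m(x)^4\,. $$
 We cover each region $\{2^i\le\jp{x}\le2^{i+1}\}$ by boundedly many discs and apply (G4). The expected supremum of $\jp{x}^{a/2}|g_m(x)|/w_m(x)$ over the part of this region in $B(0,er_n)$ is at most $C\min\{2^i/r_m,r_m/2^i\}^{a/4}$, which is summable in $i$. Thus
 $$ X_m:=\sup_{|x|\le er_n}\frac{\jp{x}^{a/2}|g_m(x)|}{w_m(x)}\qquad\text{satisfies}\quad\E[X_m]\le C\,. $$
 Moreover, $\sum_mw_m\le C_w$ for a constant $C_w$. For $1\le k<n$, let $Y_k$ be the supremum of $|x|^{a/2}|g(x)|$ over $r_k/e\le|x|\le er_{k+1}$. Then $Y_k\le C\sum_me^{-|k-m|\La a/4}X_m$, so $\E[Y_k]\le C$ as well.

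 \emph{Step 2: One event for each level.}
 A straight link can be built from crossings of boundedly many axis-parallel rectangles. By Lemma~\ref{lem:basic}(c), (G3) and the symmetry $f\mapsto-f$, there is $c_1\in(0,1)$ such that, for all $j$ and $k\ge1$, a straight $j$-link of level $k$ with $(-1)^jf>0$ exists with probability at least $c_1$. We set
 $$ p_*:=\min\{p/2,(c_1/2)^4\}\,,\qquad\ep_*:=p_*^2/8\,. $$
 By Markov's Inequality, we can choose $M$ such that the events $N_m:=\{X_m\le M/C_w\}$ and $\{Y_k\le M\}$ all have probability at least $1-\ep_*$. Next we apply Lemma~\ref{lem:robust} to each member of $\QQ_0$. We obtain a finite set $\QQ\supseteq\QQ_0$ and $\de\in(0,p/8]$ such that $d_\QQ(r)\le\de$ implies
 \begin{equation}\label{eq:rob}
  \sum_{Q\in\QQ_0}\PP\big[|T_f(rQ)|\le4M(r/e)^{-a/2}\big]\le p/8\,.
 \end{equation}
 We call $k\in\{1,\ldots,n-1\}$ good if $d_\QQ(r_k)\le\de$, and bad otherwise. Let $G_k$ be the event that for each $j$ there is
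 \begin{itemize}
  \item a $j$-link of level $k$ on which $(-1)^jf^\flat(x)>3M|x|^{-a/2}$, if $k$ is good;
  \item a straight $j$-link of level $k$ on which $(-1)^jf^\flat(x)>-M|x|^{-a/2}$, if $k$ is bad.
 \end{itemize}
 If $k$ is good, Lemma~\ref{lem:perc}, applied to $f(r_k\cdot)$, and \eqref{eq:rob} give
 $$ \PP[G_k]\ \ge\ P_{r_k}[\G]-p/8-\PP[Y_k>M]\ \ge\ p/2\,. $$
 If $k$ is bad, each of the four links exists with probability at least $c_1-\ep_*\ge c_1/2$. These four events depend on disjoint parts of the noise. Hence $\PP[G_k]\ge p_*$ in both cases.

 \emph{Step 3: Combining the levels.}
 Choose $A_0$ such that $F:=\{|f^\flat|\le A_0\text{ on }B(0,r_1)\}$ has probability at least $1-\ep_*$. Let $H_0$ and $G_n$ be the sure event, and let
 $$ H_k:=F\cap N_0\cap\bigcap_{m=1}^k(G_m\cap N_m)\,,\qquad1\le k\le n\,. $$
 We claim that for $2\le k\le n$
 \begin{equation}\label{eq:fkg}
  \PP[H_{k-1}\cap G_k]\ \ge\ \PP[H_{k-1}]\,\PP[G_k]\,.
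 \end{equation}
 This is trivial for $k=n$. Otherwise, let $J:=\{|s-k\La|\le\frac32\}$. The event $H_{k-1}$ depends only on the noise in $J$ and in the disc surrounded by $J$. The event $G_k$ depends only on the noise in $J$ and in the unbounded region outside $J$. The noise in $J$ enters $H_{k-1}$ only through $G_{k-1}$. Its contribution $f^\flat_J$ to $f^\flat$ vanishes unless $|s-k\La|<2$, and there all $j$-links lie in $K_j$. So, given the noise off $J$, both events are increasing in the Gaussian process
 $$ \big((-1)^jf^\flat_J(x):\ j\in\{0,1,2,3\},\ x\in K_j\big)\,. $$
 Its covariances are non-negative within one cone, since $q\ge0$, and they vanish between different cones. By (G3), the two events are conditionally positively correlated. Their conditional probabilities depend on disjoint parts of the noise, so \eqref{eq:fkg} follows.

 The events $N_k$ are not monotone. We deal with them by an induction similar to the one for the Lov\'asz Local Lemma. The event $H_{k-2}$ depends only on the noise in $Z_0\cup\dots\cup Z_{k-1}$, so it is independent of $N_k$. Since $H_{k-1}\subseteq H_{k-2}$, we get from \eqref{eq:fkg} that
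 $$ \PP[H_k]\ \ge\ \PP[G_k]\,\PP[H_{k-1}]-\ep_*\PP[H_{k-2}]\,,\qquad2\le k\le n\,. $$
 We deduce that $\PP[H_k]\ge\frac12\PP[G_k]\,\PP[H_{k-1}]$ for $1\le k\le n$. For $k=1$, this follows from $\PP[H_1]\ge\PP[G_1]-3\ep_*$. If it holds for $k-1$, then
 $$ \ep_*\PP[H_{k-2}]\ \le\ \frac{2\ep_*}{p_*}\,\PP[H_{k-1}]\ \le\ \tfrac14\PP[G_k]\,\PP[H_{k-1}]\,, $$
 so it holds for $k$. Using $e^{\ep'\La}\ge4$, we arrive at
 \begin{equation}\label{eq:H}
  \PP[H_n]\ \ge\ \tfrac12\,(p/4)^{n}(p_*/2)^{b_n}\ \ge\ \exp\big(-(\tfrac54+2\ep')n\La-C(b_n+1)\big)\,.
 \end{equation}

 \emph{Step 4: Repairing the bad levels.}
 On $H_n$, we have $|g(x)|\le M\jp{x}^{-a/2}$ for $|x|\le er_n$. Hence $(-1)^jf(x)>2M|x|^{-a/2}$ on the $j$-links of the good levels, and $(-1)^jf(x)>-2M|x|^{-a/2}$ on those of the bad levels.

 Let $I$ be the set of all integers which lie in $[k\La-1,(k+1)\La+1]$ for some bad $k$, and let $v:=4Mv_I$. Lemma~\ref{lem:shift}(b) gives $\|v\|^2\le Cb_n$ and $|v-4M\psi_I|\le M\jp{x}^{-a/2}$. Note that $(-1)^j\sqrt2\cos(2\theta)\ge1$ on $K_j$. The links of bad levels are straight, so $(-1)^j\psi_I\ge|x|^{-a/2}$ on them. A $j$-link of a good level meets the support of $\psi_I$ only where $s$ has distance less than $2$ from $\La\Z$. There it lies in $K_j$, so $(-1)^j\psi_I\ge0$ on the whole link. In both cases,
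 $$ (-1)^j(f+v)(x)>M|x|^{-a/2}>0 $$
 on the link. The $j$-links of the levels $1,\ldots,n-1$ form a connected subset of $B(0,r_n/e^2)\cup K_j$ which joins $B(0,r_1)$ to $\partial B(0,er_n)$. Moreover, $|f+v|\le A:=1+A_0+8M$ on $B(0,r_1)$. Thus, on $H_n$, the field $f+v$ realizes the event $\A_4:=\A_4(r_1,A,r_n)$. By (G1) and H\"older's Inequality,
 $$ \PP[H_n]\ \le\ \E\big[\1_{\A_4}e^{I(v)-\|v\|^2/2}\big]\ \le\ \PP[\A_4]^{1/(1+\ep')}\,e^{\|v\|^2/(2\ep')}\,. $$
 Together with \eqref{eq:H} and the choice of $\ep'$, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
 Since $a<3/2$, we can choose $\ep>0$ with $\frac54+2\ep<2-\frac a2$. Let $\La$, $\QQ$, $\de$ and $A$ be given by Lemma~\ref{lem:lower}. Comparing its estimate with Lemma~\ref{lem:upper} for $\rho=e^\La$ and $R=e^{n\La}$, we get
 $$ C(b_n+1)\ \ge\ \big(2-\tfrac a2-\tfrac54-\ep-o(1)\big)\,n\La\ \ge\ \ep n\La $$
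 for all large $n$. So the integers $m=k\La$ with $d_\QQ(e^m)>\de$ have positive lower density. The last assertion follows because each pattern of $\QQ$ is a continuity set of $P^0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sing}]
 Let $\QQ$ be given by Theorem~\ref{thm:main}, and let its members lie in $B(0,d)$. There are only finitely many patterns. Hence there are a pattern $F$ of $\QQ$, viewed as an event, a number $\de'>0$ and a set $\mathcal M_0\subset\N$ of positive upper density such that
 \begin{equation}\label{eq:bias}
  P_{e^m}[F]\ \ge\ P^0[F]+2\de'\qquad\text{for all }m\in\mathcal M_0\,.
 \end{equation}
 If $\mathcal M\subset\N$ has positive upper density, then so has $\mathcal M\cap(\mathcal M+l)$ for arbitrarily large $l$. Indeed, among sufficiently many translates of $\mathcal M$ by multiples of a given integer, two must intersect in a set of positive upper density. So we find $l_1<l_2<\dots$ such that all sets $\mathcal M_i:=\mathcal M_{i-1}\cap(\mathcal M_{i-1}+l_i)$ are infinite. We choose $m_n\in\mathcal M_n$ tending to infinity. Then $m_n-l_i\in\mathcal M_0$ whenever $i\le n$. Let $P$ be a limit point of $(P_{e^{m_n}})_{n\in\N}$.

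 Now let $D$ be open and non-empty, and fix $z_0\in D$. We work in $\HH_D$. There are integers $N_i\to\infty$ such that, for large $i$, the $N_i^2$ families
 $$ z_0+e^{-l_i}(\QQ+3dz)\,,\qquad z\in\{1,\ldots,N_i\}^2\,, $$
 lie in $D$. Let $\Xi_i$ be the fraction of these families which show the pattern $F$, and let $F_i:=\{\Xi_i\ge P^0[F]+\de'\}$.

 Under $P^0$, the variable $\Xi_i$ has mean $P^0[F]$ and variance at most $N_i^{-2}$. Under $P_{e^{m_n}}$ with $n\ge i$, its mean is at least $P^0[F]+2\de'$ by \eqref{eq:bias}. Its variance is at most $CN_i^{-a/4}$, by Lemma~\ref{lem:basic}(b) with $r=e^{m_n-l_i}$. Chebyshev's Inequality yields
 $$ P^0[F_i]\le CN_i^{-2}\qquad\text{and}\qquad P_{e^{m_n}}[F_i]\ge1-CN_i^{-a/4}\quad(n\ge i)\,. $$
 The closure $\overline{F_i}$ has the same $P^0$-probability as $F_i$, and $P[\overline{F_i}]\ge1-CN_i^{-a/4}$ by the Portmanteau Theorem. Pass to a sub-sequence along which $N_i^{-a/4}$ is summable. By the Borel--Cantelli Lemma, the event that infinitely many $\overline{F_i}$ occur has probability one under $P$ and zero under $P^0$.
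\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ex}]
 We verify the conditions. Let $S=(0,\infty)$,
 $$ \nu(d\la)=\alpha\,\de_{1/2}(d\la)+\frac{\beta}{\Gamma(a/2)}\,\la^{a/2-1}e^{-\la}\,d\la\,,\qquad q(x,\la)=2\sqrt{\la/\pi}\;e^{-2\la|x|^2}\,. $$
 The convolution of $q(\cdot,\la)$ with itself is $e^{-\la|x|^2}$, and the $\nu$-integral of this function is the given covariance. Condition \ref{en:pos} is obvious. The squared norms in condition \ref{en:dec} are constant multiples of
 $$ \int\la\,e^{-4\la|x|^2}\nu(d\la)\le C\jp{x}^{-2-a}\quad\text{and}\quad|x|^2\int\la^3e^{-4\la|x|^2}\nu(d\la)\le C\jp{x}^{-4-a}\,. $$
 Finally, $\varrho(\xi)=c\int\la^{-1}e^{-|\xi|^2/(4\la)}\nu(d\la)$. Restricting this integral to $\la\in[|\xi|^2,2|\xi|^2]$ shows condition \ref{en:spec}.
\end{proof}

It remains to prove the three auxiliary lemmas.

\begin{proof}[Proof of Lemma \ref{lem:shift}]
 (a) Let $\varphi_0\neq0$ have a smooth, even, non-negative Fourier transform with support in $B(0,\min\{c_0,1\}/2)$. Then $\varphi_0$ is real, and positive on $B(0,1)$. Let $\varphi$ be a large multiple of $\varphi_0^2$. Its Fourier transform is supported in $B(0,c_0)$, so condition \ref{en:spec} yields
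 $$ \|u_r\|^2\ \le\ C\int r^{4-a}|\hat\varphi(r\xi)|^2|\xi|^{2-a}\,d\xi\ =\ C\int|\hat\varphi(\xi)|^2|\xi|^{2-a}\,d\xi\,. $$

 (b) The function $\psi(x):=\sqrt2\cos(2\theta)|x|^{-a/2}\vartheta(s)$ is smooth and compactly supported. We have $\psi_I=\sum_{m\in I}\psi^m$ with $\psi^m:=e^{-ma/2}\psi(e^{-m}\cdot)$. Let $\omega:\C\to[0,1]$ be smooth and even, equal to $1$ on $B(0,c_0/2)$ and supported in $B(0,c_0)$. We define $v_I$ by $\hat v_I:=\omega\hat\psi_I$.

 As $\hat\psi$ is a Schwartz function, $(1-\omega(\xi))\,e^{m(2-a/2)}\hat\psi(e^m\xi)$ and its derivatives up to order two have $L^1$-norm at most $Ce^{-m}$. Hence $|v_I(x)-\psi_I(x)|\le Ce^{-m_0}\jp{x}^{-2}$, which is the asserted bound if $m_0$ is large.

 Let $b(\xi):=|\xi|^{2-a/2}|\hat\psi(\xi)|$. The sum $\sum_{m\in\Z}b(e^m\xi)$ is bounded uniformly in $\xi$. So condition \ref{en:spec} yields
 $$ \|v_I\|^2\ \le\ C\int\Big(\sum_{m\in I}b(e^m\xi)\Big)^2\frac{d\xi}{|\xi|^2}\ \le\ C\sum_{m\in I}\int b(e^m\xi)\frac{d\xi}{|\xi|^2}\ \le\ C\,\#I\,. \qedhere $$
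\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:basic}]
 (a) This follows from \eqref{eq:tau}, since $\zeta$ is independent of $\tau$ and its density is bounded by a constant.

 (b) Let the members of $\QQ$ lie in $B(0,d)$ with $d\ge1$. We may assume $|z|\ge5d$. Let $\rho:=r|z|/4$, and let $f'$ be the field with kernel $\chi(x/\rho)q(x,\la)$, where $\chi$ is the cut-off function used above. Its restrictions to $B(0,rd)$ and $B(rz,rd)$ are independent. By condition \ref{en:dec} and (G4), the expected supremum of $|f-f'|$ over either disc is at most $C\rho^{-a/2}$. Set $t:=|z|^{-a/4}$. The patterns of $f$ and $f'$ can differ only if one of these suprema exceeds $tr^{-a/2}$, or if $|T_f|\le tr^{-a/2}$ for one of the rescaled quads. By Markov's Inequality and (a), both events have probability at most $Ct$.

 (c) Theorem 1 of \cite{kst23} states the following. For each $k\ge1$, there is an increasing homeomorphism $\Psi_k$ of $[0,1]$ such that, for every positively associated bond percolation which is invariant under the symmetries of $\Z^2$, the probability of crossing $[-kn,kn]\times[-n,n]$ in the long direction is at least $\Psi_k$ of the probability of crossing it in the short direction.

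 We apply it to the set of edges of $\eta\Z^2$ on which $f>0$. This model is invariant and positively associated, by condition \ref{en:pos} and (G3). By duality, symmetry and (a), any axis-parallel square is crossed by a path in $\{f>0\}$ with probability $1/2$. As $\{f>0\}$ is open, the same square is crossed in the bond model with probability at least $1/3$, if the lattice is fine enough and fits the square. Thus every axis-parallel rectangle of aspect ratio $k$ is crossed in the long direction by a path in $\{f>0\}$ with probability at least $\Psi_k(1/3)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:perc}]
 We consider critical site percolation on the triangular lattice with a mesh tending to zero. In this limit, the probability that an annulus with ratio of radii $t$ is crossed by four arms of alternating colour is $t^{-5/4+o(1)}$ as $t\to\infty$. For six disjoint arms which are not all of the same colour, it is $t^{-35/12+o(1)}$, see \cite[Theorem 4]{sw01}. By the arm separation lemmas, RSW and the FKG Inequality for locally monotone events (see \cite{k87} and \cite[Section 4]{n08}), it costs only a constant factor, independent of $t$, to prescribe the landing arcs of the arms and to extend them through disjoint corridors of fixed shape.

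 Hence, if $\La$ is large, the following event has probability at least $2e^{-(5/4+\ep)\La}$ for all small meshes. For each $j$, there is a $j$-link of level $0$, blue for even $j$ and yellow for odd $j$, and the four arms $\gamma_j$ are disjoint simple paths with
 $$ \gamma_j\subset\{|\theta-j\pi/2|\le\pi/16\}\cup\{3\le s\le\La-3\}\,. $$
 We may assume that the arms meet the circles $s=-1$ and $s=\La+1$ only at their endpoints.

 We lift the arms to the strip $[-1,\La+1]\times\R$ with coordinates $(s,\theta)$. Let $\tilde\gamma_j$ be a lift of $\gamma_j$, and let $\eta>0$ be small. Suppose that $\tilde\gamma_j$ comes within distance $4\eta$ of one of its translates by a non-zero multiple of $2\pi$ in the $\theta$-direction. Each of the other three arms has a lift which separates these two paths. So some segment of length at most $4\eta$ meets lifts of all four arms, and it must then meet $\{3\le s\le\La-3\}$. The other three arms provide six disjoint arms, not all of the same colour, from distance $C\eta$ of this segment to distance $1$. By a union bound, this has probability at most $C(\La)\,\eta^{-2}\eta^{35/12+o(1)}$ for small meshes. We fix $\eta$ so small that this bound is less than $e^{-(5/4+\ep)\La}$.

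 Suppose that this does not happen. Cut the strip into rectangular cells of diameter at most $\eta$, periodically in $\theta$. Take the union of all cells which meet the open $\eta$-neighbourhood of $\tilde\gamma_j$, and add the bounded components of its complement in the strip. The result is a topological rectangle whose left and right sides lie on the two sides of the strip. It is disjoint from its translates, so it projects onto a quad, which is crossed by $\gamma_j$.

 This quad lies in $U_j$. Indeed, consider either of the two parts of $U_j$ outside $\{3\le s\le\La-3\}$ which lie in $K_j$. Each lift of this part contains an endpoint of a translate of $\tilde\gamma_j$ and is disjoint from the lifts of the other arms. Since those lifts separate the translates of $\tilde\gamma_j$ from each other, $\tilde\gamma_j$ visits only one lift of each part. So the chosen cells lie in the union of these two lifts and the band $\{2\le s\le\La-2\}$, and the complement of this union has no bounded component.

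 Let $\QQ^j$ be the finite set of all quads in $U_j$ which can arise in this way. Let $Q^\perp$ denote the quad $Q$ with the two pairs of sides exchanged. We say that $Q$ is $j$-crossed if either $j$ is even and $Q$ is crossed, or $j$ is odd and $Q^\perp$ is not crossed. We view $V_j$ as a quad whose left and right sides lie on the sides of $K_j$. Let $\G$ be the event that, for each $j$, the quad $V_j$ and at least one member of $\QQ^j$ are $j$-crossed. Let $\QQ_0$ consist of these quads $Q$ and the corresponding $Q^\perp$.

 We have shown that $\G$ has probability at least $e^{-(5/4+\ep)\La}$ for all small meshes. As $\G$ is a continuity set of $P^0$, the same bound holds for $P^0[\G]$. Finally, let $g$ and $\ell$ be as in the statement. A $j$-crossed quad $Q$ then satisfies $T_g(Q)>\ell$ if $j$ is even, and $T_g(Q^\perp)<-\ell$ if $j$ is odd. In both cases, it contains a path from left to right on which $(-1)^jg>\ell$. These paths form the required links.
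\end{proof}

\end{document}
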